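# Polynomial cohomology of nilpotent groups is a quasi-isometry invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kyed and Petersen introduced the polynomial cohomology $H^n_{(k)}(G)$ and computed it for nilpotent groups in degree $n=1$, where it depends only on the asymptotic cone. We prove that it is a quasi-isometry invariant for all $n$ and $k$, with control of leading terms. This separates a continuum of seven-dimensional groups with the same Carnot group and the same cohomology ring. A sharper result in degree one shows that Carnot filiform groups are quasi-isometrically rigid among nilpotent Lie groups. It also completes the quasi-isometry classification of simply connected nilpotent Lie groups of dimension at most six, which was open already in dimension five.

## 1. Introduction

Throughout, $G$ and $G'$ are connected, simply connected nilpotent Lie groups with left-invariant Riemannian metrics. We write $\mathfrak g_{[i]}$ for the lower central series, $\mathfrak g_\infty=\bigoplus\mathfrak g_{[i]}/\mathfrak g_{[i+1]}$ for the associated Carnot algebra, and $G_\infty$ for its group. The space of polynomials on $G_\infty$ that are homogeneous of degree $k$ under the dilations is $\mathcal P^k$.

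### Known results

Kyed and Petersen [KP] define $H^n_{(k)}(G)=H^n_{(k)}(G,\mathbb R)$ by deriving the functor of $k$-th order invariants. Their main theorems state that
$$H^n_{(k)}(G)\cong H^n(G,\mathrm{Pol}_{k-1}(G)),\qquad H^1_{(k)}(G)\cong \mathrm{Pol}_k(G)/\mathrm{Pol}_{k-1}(G),$$
and that $\mathrm{Pol}_k(G)$ is the space of ordinary polynomials of weighted degree at most $k$, also after restriction to a lattice. Antonelli and Le Donne [ALD] later weakened the condition characterising polynomials.

Thus $H^1_{(k)}(G)\cong\mathcal P^k$. Since $G_\infty$ is a quasi-isometry invariant (Pansu [P2]), so is polynomial cohomology in degree $n=1$. For $k=1$ one has ordinary cohomology. Its invariance is due to Shalom [Sh] for Betti numbers, to Sauer [Sa] for the ring, and to Gotfredsen and Kyed [GK] for groups without lattices. Compatibility of the ring isomorphism with Pansu's isomorphism is studied in [MST, Bu]. Dehn functions separate some further groups [GLP]. I know of no invariance result for general $n$ and $k$.

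Conjecturally, quasi-isometric $G$ and $G'$ are isomorphic. The smallest open case has been the pair of five-dimensional filiform groups $L_{5,6}$, $L_{5,7}$, which have the same Carnot group and cohomology ring [Co, KLN].

The preprint [Da] announces the conjecture for finitely generated groups. It deduces it from the claim that integrably measure equivalent nilpotent groups have isomorphic Mal'cev completions. That claim is contradicted by [DLT, Theorem 1.4], by which nilpotent groups with the same Carnot group are $L^p$ orbit equivalent for some $p>1$. I therefore treat the conjecture as open.

### New results

Let $\mathcal A_k(G)=\mathrm{Pol}_k(G)\otimes\Lambda\mathfrak g^*$ be the differential forms whose coefficients in a left-invariant coframe have degree at most $k$. Put $\mathcal A=\bigcup_k\mathcal A_k$. Left-invariant vector fields lower degrees, so each $\mathcal A_k$ is a subcomplex, and $\mathcal A_k/\mathcal A_{k-1}=\mathcal P^k\otimes\Lambda\mathfrak g^*$ has differential $1\otimes d$. By [KP] and van Est's theorem,
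$$H^n_{(k+1)}(G)\cong H^n(\mathcal A_k(G)).\tag{1}$$

**Theorem 1.** *Suppose that $G$ and $G'$ are quasi-isometric. Then there are a graded isomorphism $A:G_\infty\to G'_\infty$, a quasi-isomorphism of complexes $\Phi:\Lambda\mathfrak g'^*\to\Lambda\mathfrak g^*$, and a filtered cochain map*
$$T:\mathcal A(G')\to\mathcal A(G)\qquad\text{with}\qquad\operatorname{gr}T=A^*\otimes\Phi.$$
*It induces isomorphisms*
$$H^n_{(k)}(G')\cong H^n_{(k)}(G)\qquad\text{for all }n\ge0,\ k\ge1,$$
*compatible with the maps $H^n_{(k)}\to H^n_{(k+1)}$. Such isomorphisms also exist for quasi-isometric finitely generated torsion-free nilpotent groups.*

With its statement about leading terms, Theorem 1 detects differences that the theorems of Pansu and Sauer miss. For $\alpha\ge1$ put $\beta=1-2\alpha$. Let $\mathfrak g_\alpha$ have basis $e_1,\dots,e_7$ and brackets $[e_1,e_i]=e_{i+1}$ for $2\le i\le6$, together with
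$$[e_2,e_3]=\alpha e_5,\quad[e_2,e_4]=\alpha e_6,\quad[e_2,e_5]=(\alpha-\beta)e_7,\quad[e_3,e_4]=\beta e_7.$$

**Theorem 2.** *The groups $G_\alpha$, $\alpha\ge1$, have isomorphic Carnot groups and isomorphic real cohomology rings. No two of them are quasi-isometric.*

Now let $\mathfrak g$ be two-generated with $\dim\mathfrak g_{[3]}/\mathfrak g_{[4]}=1$. This includes every filiform algebra of dimension at least four. Choose generators $X,Y$ with $[Y,[X,Y]]\in\mathfrak g_{[4]}$. The ideal $\mathfrak k=\mathbb RY+\mathfrak g_{[2]}$ does not depend on this choice. Put
$$q(\mathfrak g)=\dim\mathfrak k/[\mathfrak k,\mathfrak k]\ge3.$$
This is the dimension of the first cohomology of $\mathfrak g$ with coefficients in the polynomials on $G/\exp\mathfrak k$. The quotient $\mathfrak g/[\mathfrak k,\mathfrak k]$ is the model filiform algebra $\mathfrak l_{q+1}$. Here $\mathfrak l_n$ has basis $x,y_0,\dots,y_{n-2}$ and brackets $[x,y_j]=y_{j+1}$.

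**Theorem 3.** *Let $\mathfrak g,\mathfrak g'$ be two such algebras. If $G\times\mathbb R^m$ and $G'\times\mathbb R^m$ are quasi-isometric for some $m\ge0$, then $q(\mathfrak g)=q(\mathfrak g')$.*

**Corollary 4.** *Quasi-isometric groups $G$ and $G'$ are isomorphic if*

*(a) $G'$ is a Carnot filiform group, of any dimension; or*

*(b) $\dim G'\le6$.*

The general conjecture is not proved here.

## 2. A stationary model of a quasi-isometry

This section assembles known ideas. Invariant measures on the space of translates come from Shalom [Sh], averaged pullbacks of forms from Antonelli and Young [AY], and almost sure differentiability at infinity from Austin [Au] and Cantrell [Ca].

Choose complements $\mathfrak g_{[i]}=V_i\oplus\mathfrak g_{[i+1]}$, and identify both $G$ and $G_\infty$ with $\bigoplus V_i$ by exponential coordinates. Let $\delta_R$ act on $V_i$ by $R^i$, and let $p$ be the projection to $V_1$. The group laws
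$$z\cdot_Rz'=\delta_R^{-1}(\delta_Rz\,\delta_Rz')$$
are polynomial in $z,z',1/R$. They preserve Lebesgue measure and converge to the law $\cdot_\infty$ of $G_\infty$. By Pansu's theorem [P1, Br], $R^{-1}\operatorname{dist}(\delta_Rz,\delta_Rz')$ converges locally uniformly to a Carnot–Carathéodory metric on $G_\infty$. Fix a probability density $\rho\in C_c^\infty(G)$.

**Smoothing.** A compactly supported probability measure $\nu$ on $G'$ has a unique barycentre $b$, defined by $\int\log(b^{-1}y)\,d\nu(y)=0$. Indeed, solving this equation layer by layer expresses $b$ as a polynomial in finitely many moments of $\nu$. The barycentre commutes with left translations.

Let $f_0:G\to G'$ be a quasi-isometry, which we may take to be Borel. Let $f(g)$ be the barycentre of $(f_0)_*(\rho(g^{-1}z)\,dz)$. If $f_0(1)=1$, then $f$ and each of its derivatives at $1$ are bounded in terms of the quasi-isometry constants. The construction commutes with left translations in both groups. Hence $f$ is at bounded distance from $f_0$, and the maps
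$$(f\cdot g)(z)=f(g)^{-1}f(gz),\qquad g\in G,$$
have compact closure $\Omega$ in $C^\infty(G,G')$. The elements $F\in\Omega$ are quasi-isometries with common constants, and the same formula defines a right action of $G$ on $\Omega$. Since $G$ is amenable, we can fix an ergodic invariant probability measure $\mu$ on $\Omega$.

**Averaged forms.** Let $(\pi_0(g)\phi)(F)=\phi(F\cdot g)$ on $L^2(\mu)$. Let $\mathcal S$ be the algebra of continuous functions on $\Omega$ with continuous derivatives of all orders along the action.

For $\omega\in\Lambda\mathfrak g'^*$ put $\tilde\omega(F)=(F^*\omega)_1$. In the left-invariant coframe, $(F^*\omega)_g=\tilde\omega(F\cdot g)$. So $\omega\mapsto\tilde\omega$ is a map of differential algebras into the Chevalley–Eilenberg complex $\mathcal S\otimes\Lambda\mathfrak g^*$. By invariance of $\mu$,
$$\Phi\omega=\int\tilde\omega\,d\mu$$
defines a cochain map.

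**Lemma 5.** *There is a graded isomorphism $A:G_\infty\to G'_\infty$ with the following property. Every sequence $R\to\infty$ has a subsequence along which, for almost every $F$:*

*(a) $\tilde\omega(F\cdot\delta_Rz)\to\Phi\omega$ weak-star in $L^\infty(dz)$, for all $\omega$;*

*(b) $F_R:=\delta_R^{-1}F\delta_R\to A$ locally uniformly.*

*Proof.* For $\chi\in C_c(G)$, the operators $E_R=\int\chi(z)\pi_0(\delta_Rz)\,dz$ are uniformly bounded. We have $\delta_Rz\,g=\delta_R(z\cdot_R\delta_R^{-1}g)$, so $E_R(\pi_0(g)-1)\to0$ for each $g$. By ergodicity, the ranges of the operators $\pi_0(g)-1$ span a dense subspace of $\mathbf 1^\perp$. Hence $E_R\phi\to\int\chi\int\phi\,d\mu$ in $L^2(\mu)$. A diagonal argument over a countable $L^1$-dense set of $\chi$ gives (a).

Define $A_1X=\int p(dF_1X)\,d\mu$ for $X\in V_1$, and fix $F$ satisfying (a). By Pansu's theorem and Arzelà–Ascoli, every subsequence of $F_R$ has a further subsequence converging locally uniformly to a bi-Lipschitz homeomorphism $F_\infty:G_\infty\to G'_\infty$.

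The derivative of $pF_R$ along the $\cdot_R$-left-invariant field $X\in V_1$ is $p(d(F\cdot\delta_Rz)_1X)$. By (a), this converges weakly to $A_1X$. Thus $pF_\infty-A_1p$ has vanishing horizontal derivatives, and so is zero.

The curve $t\mapsto F_\infty(z\exp tX)$ is Lipschitz, hence horizontal. It is therefore determined by its starting point and its projection, so it equals $F_\infty(z)\exp(tA_1X)$. Since $\exp V_1$ generates $G_\infty$, the map $F_\infty$ is the graded homomorphism with first layer $A_1$. It is independent of $F$ and of the subsequence, which proves (b). ∎

By (b) and dominated convergence,
$$\|pF(g)-A_1pg\|_{L^2(\mu)}=o(\operatorname{dist}(1,g))\qquad(g\to\infty).\tag{2}$$

## 3. Proof of Theorem 1

Fix one sequence $R\to\infty$ and one $F$ as in Lemma 5. Regard forms on $G$ as functions $G\to\Lambda\mathfrak g^*$. Say that a smooth form $\psi$ has *asymptotic term* $\psi_k\in\mathcal P^k\otimes\Lambda\mathfrak g^*$ if
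$$R^{-k}\psi(\delta_Rz)\to\psi_k(z)$$
weak-star in $L^\infty$ of each compact set. We allow $\psi_k=0$.

If $\eta\in\mathcal A_k(G')$ has degree $k$ part $\eta_k$, then $F^*\eta$ has asymptotic term $(A^*\otimes\Phi)\eta_k$. Indeed, for $\eta=\phi\,\omega$, the rescaled form is the product of $R^{-k}\phi(\delta_RF_R(z))$, which converges locally uniformly, and $\tilde\omega(F\cdot\delta_Rz)$, which converges weak-star.

The next lemma turns asymptotic terms back into polynomial forms. It needs no rate of convergence, even when $l$ is much smaller than $k$.

**Lemma 6.** *Suppose that $\psi$ and $d\psi$ have asymptotic terms $\psi_k$ and $\zeta_l$, of degrees $k$ and $l$. Then there is a polynomial form $\eta$ with*
$$\eta\in\psi_k+\mathcal A_{k-1}(G),\qquad d\eta\in\zeta_l+\mathcal A_{l-1}(G).$$

*Proof.* Average over left translations: $\psi^R(g)=\int\rho(z')\psi(\delta_Rz'\,g)\,dz'$. This operation commutes with $d$. We have
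$$R^{-k}\psi^R(\delta_Rz)=\int\rho(z'\cdot_Rz^{-1})\,R^{-k}\psi(\delta_Rz')\,dz'\ \longrightarrow\ \int\rho(z')\,\psi_k(z'\cdot_\infty z)\,dz'.$$
All $z$-derivatives converge too, since they fall on $\rho$. The limit is $\psi_k(z)$ plus a polynomial of lower degree.

Let $t_j$ denote the part of weighted degree $j$ of the Taylor series at the identity. We have shown that $R^{j-k}t_j(\psi^R)$ tends to $\psi_k$ for $j=k$ and to $0$ for $j>k$. In particular,
$$t_k(\psi^R)\to\psi_k,\qquad t_j(\psi^R)\to0\quad(j>k).$$
Likewise $t_l(d\psi^R)\to\zeta_l$, and $t_j(d\psi^R)\to0$ for $j>l$.

Give the space of formal forms $\hat{\mathcal A}=\prod_j\mathcal P^j\otimes\Lambda\mathfrak g^*$ the product topology. The operator $d$ is continuous on it, so its graph is closed. The sum of the graph and the finite-dimensional space $\mathcal A_{k-1}\times\mathcal A_{l-1}$ is therefore closed. The pair $(\psi_k,\zeta_l)$ is a limit of elements of this sum, so it belongs to the sum. This is the assertion. ∎

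**Construction of $T$.** The complex $\mathcal A(G')$ is the polynomial de Rham complex of a vector space. Its cohomology is therefore $\mathbb R$, in degree zero. For $n\ge1$, the space $Z^n$ of closed polynomial $n$-forms thus has two exhaustive filtrations by finite-dimensional subspaces:
$$E_l=Z^n\cap\mathcal A_l,\qquad E'_k=d\mathcal A^{n-1}_k.$$
Any two such filtrations have a common adapted basis: take bases of complements of $E_{l-1}\cap E'_k+E_l\cap E'_{k-1}$ in $E_l\cap E'_k$.

For each basis vector choose a primitive $\eta$ of least degree. The constant $1$, these forms $\eta$, and the forms $d\eta$ make up a basis of $\mathcal A(G')$. Those of degree at most $k$ make up a basis of $\mathcal A_k(G')$.

For each chosen $\eta$, apply Lemma 6 to $\psi=F^*\eta$, with $k=\deg\eta$ and $l=\deg d\eta$. Call the resulting form $T\eta$. Put $T(d\eta)=d(T\eta)$ and $T1=1$. Then $T$ is a filtered cochain map with $\operatorname{gr}T=A^*\otimes\Phi$.

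**The induced maps are isomorphisms.** We argue as in Zeeman's comparison theorem. Let $C_k$ be the mapping cone of $T:\mathcal A_k(G')\to\mathcal A_k(G)$. Then $C_0$ is the cone of $\Phi$, and $C=\bigcup C_k$ is acyclic. Since $A^*$ is bijective,
$$C_k/C_{k-1}\cong\mathcal P^k\otimes C_0.$$
Suppose that $C_0$ is not acyclic, and let $n$ be least with $H^n(C_0)\ne0$. Then $H^{n-1}(C_k/C_{k-1})=0$, so every map $H^n(C_{k-1})\to H^n(C_k)$ is injective. Hence $H^n(C_0)$ embeds in $H^n(C)=0$, a contradiction.

So $C_0$ is acyclic, and by induction so is every $C_k$. With (1), this proves the theorem for Lie groups.

Finally, let $\Gamma$ be a lattice in $G$. Restriction identifies $\mathrm{Pol}_k(G)$ with $\mathrm{Pol}_k(\Gamma)$ [KP, Theorem 6.1]. This module is an iterated extension of trivial ones, so Nomizu's theorem [No] and the five lemma give $H^n_{(k+1)}(\Gamma)\cong H^n_{(k+1)}(G)$. Every finitely generated torsion-free nilpotent group is a cocompact lattice in its Mal'cev completion, so the last assertion follows. ∎

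## 4. Proof of Theorem 2

Let $\mathfrak g=\mathfrak g_\alpha$. Its Carnot algebra is $\mathfrak l_7$. Both algebras are graded by giving $e_i$ the *grade* $i$.

### 4.1 The relation module

Write $\mathfrak g=\mathfrak f/\mathfrak r$, with $\mathfrak f$ free on $x=e_1$ and $y=e_2$. Put $y_i=(\operatorname{ad}x)^iy$ and $B_{ij}=[y_i,y_j]$, so that
$$[x,B_{ij}]=B_{i+1,j}+B_{i,j+1}.\tag{3}$$
Consider the relators
$$a=B_{01}-\alpha y_3,\qquad b=B_{12}-\beta y_5,\qquad c=y_6,\qquad w=B_{23}.$$
Their lowest-order terms $B_{01},B_{12},y_6,B_{23}$ present $\mathfrak l_7$. To see this, induct on $i+j$: by (3), the $B_{ij}$ with a given index sum agree up to sign, and one of them vanishes. The graded algebra $\mathfrak f/(a,b,c,w)$ therefore has dimension at most seven, and equals $\mathfrak g$.

Let $U$ be the completion of the enveloping algebra at its augmentation ideal $I$. Let $M$ be the completed relation module $\mathfrak r/[\mathfrak r,\mathfrak r]$. It is generated by $a,b,c,w$. From (3),
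$$\begin{aligned}
B_{02}&=xa+\alpha y_4,& B_{03}&=x^2a-b+(\alpha-\beta)y_5,\\
B_{14}&=x^2b+\beta xc-w,& B_{05}&=x^4a-3x^2b+(\alpha-3\beta)xc+w.
\end{aligned}$$
The Jacobi identity for $y_0,y_1,y_2$ reads
$$yb+\beta B_{05}-y_1xa-\alpha B_{14}+y_2a+\alpha w=0.$$
Since $2\alpha+\beta=1$, this gives
$$w\equiv3\beta^2xc-yb\pmod{I^2M}.\tag{4}$$
In particular $w\in IM$. Hence $B_{15}=xB_{14}-xw$ lies in $I^2M$, and
$$yc=B_{06}=xB_{05}-B_{15}\in I^2M.\tag{5}$$
Modulo $I^3M$ we have $B_{25}=xB_{15}-y_1c\equiv-y_1c$ and $B_{34}=x^2w-B_{25}\equiv y_1c$. The Jacobi identity for $y_0,y_2,y_3$ therefore gives $yw+(2\alpha-\beta)y_1c\equiv0$. Substitute (4), and use $yx=xy-y_1$, relation (5), and $2\alpha-\beta=4\alpha^2-\beta^2$. The result is
$$y^2b\equiv J\,y_1c\pmod{I^3M},\qquad J=4(\alpha^2-\beta^2)=4(3\alpha-1)(1-\alpha).\tag{6}$$

### 4.2 The cohomology ring

Write $\mathfrak l_7=\mathbb Rx\ltimes E$, where $E$ is a Jordan block of size six. The Jordan blocks of $\Lambda^2E$ have sizes $9,5,1$, and those of $\Lambda^3E$ have sizes $10,6,4$. Since
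$$H_n(\mathfrak l_7)=\operatorname{coker}(x|\Lambda^nE)\oplus\big(x\wedge\ker(x|\Lambda^{n-1}E)\big),$$
the grades in $H_1,H_2,H_3$ are respectively
$$\{1,2\},\qquad\{5,7,8,9\},\qquad\{9,10,11,12,12,14\}.$$
The others follow by Poincaré duality, $j\mapsto28-j$.

The algebra $\mathfrak g$ degenerates to $\mathfrak l_7$ compatibly with grades. By semicontinuity and the Euler characteristic in each grade, its homology can differ only by cancellation of the pairs in grades $9$, $14$ and $19$. The pair in grade $9$ cancels by (4), and the pair in grade $19$ cancels by duality.

In grade $14$, the boundary map from $e_{1247},e_{1256},e_{1346},e_{2345}$ (rows) to $e_{167},e_{257},e_{347},e_{356}$ (columns) is, up to sign,
$$\begin{pmatrix}-\alpha&1&1&0\\ \alpha-\beta&1&0&1\\ \beta&0&1&1\\ 0&\beta&\alpha-\beta&-\alpha\end{pmatrix}.$$
Its determinant is $\pm4(\alpha^2-\alpha\beta+\beta^2)\neq0$. So the grades in $H^1,\dots,H^4$ of $\mathfrak g$ are
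$$\{1,2\},\qquad\{5,7,8\},\qquad\{10,11,12,12\},\qquad\{16,16,17,18\}.\tag{7}$$

By Poincaré duality, the ring is determined by the products of three classes of positive degree into $H^7$. The only possible triples of grades are $(2,8,18)$ and $(8,8,12)$. Both products are nonzero. Indeed, the class of grade $8$ is
$$\omega=e^{17}+(\alpha-2\beta)e^{26}+\beta e^{35}.$$
The form $e^2\wedge\omega$ is not a combination of $de^{37}$ and $de^{46}$, so it is not exact. The product of $\omega^2$ with the closed form $e^{237}-e^{246}+e^{345}$ is $2(\alpha-3\beta)e^{1234567}\ne0$. After a change of basis, the ring is therefore independent of $\alpha$.

We record another consequence of (7). The elements $a,b,c$ generate $M$ minimally. The minimal generators of the kernel of $U^3\to M$ correspond to $\operatorname{Tor}_1(\mathbb R,M)=H_3(\mathfrak g)$. So this kernel is zero in grades at most $9$, and has dimension at most two in grade $11$. The relations $xyc\equiv0$ and (6) account for both dimensions. Consequently
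$$yb\notin\mathbb R\,xc+I^2M,\qquad y_1c\notin I^3M.\tag{8}$$

### 4.3 Invariance of $J$

Suppose that $G=G_\alpha$ and $G'=G_{\alpha'}$ are quasi-isometric. Take $T$ from Theorem 1, with $V_1=\langle x,y\rangle$ in both algebras. We use the same letters for the generators and relators of both.

By Poincaré–Birkhoff–Witt, the pairing $(D,\phi)\mapsto(D\phi)(1)$ identifies $U/I^{k+1}$ with the dual of $\mathrm{Pol}_k(G)$. The dual of $\mathcal A(G)$ is then the completed Chevalley–Eilenberg resolution $(U\otimes\Lambda\mathfrak g,\partial)$. The transpose $T^t$ is a chain map preserving the $I$-adic filtrations. Its associated graded is $A\otimes\Phi^t$, where $A$ acts on $\operatorname{gr}U=U(\mathfrak g_\infty)$ as an algebra isomorphism.

Write a Lie polynomial as $D^xx+D^yy$ in the free associative algebra, and send it to $D^x\otimes x+D^y\otimes y$. This is the Magnus embedding. It identifies $M$ with the kernel of $\partial:U\otimes V_1\to U$. Choose a $U'$-linear retraction $r:U'\otimes\mathfrak g'\to U'\otimes V_1$ with $\partial r=\partial$, and put
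$$\tau=rT^t|_M:M\to M'.$$
This map has two properties.

**(i)** *If $D\in I^k$, and $D'\in I'^k$ represents the image of $D$ under $A$, then $\tau(Dm)\equiv D'\tau(m)$ modulo $I'^{k+1}M'$.*

To prove this, write $m=\partial\gamma$ with $\gamma\in U\otimes\Lambda^2\mathfrak g$. Then $T^t(D\gamma)\equiv D'T^t\gamma$ modulo $I'^{k+1}$. Now apply the $U'$-linear map $r\partial$, whose image lies in $M'$.

**(ii)** *The map $\tau$ preserves the filtration $W_j=M\cap(I^{j-1}\otimes V_1)$, and $\operatorname{gr}_W\tau$ is induced by $A$.*

This holds because $rT^t$ has associated graded $A\otimes A_1$ on $U\otimes V_1$.

The module $\operatorname{gr}_WM$ lies in the relation module of $\mathfrak l_7$ and contains its generators. So the two are equal, and
$$W_j=I^{j-3}a+I^{j-5}b+I^{j-7}c+I^{j-7}w,$$
where $I^k=U$ for $k\le0$. A graded automorphism of $\mathfrak l_7$ has the form $Ax=sx+s_1y$, $Ay=ty$, with $st\ne0$. It multiplies a Lie monomial of bidegree $(i,j)$ in $(x,y)$ by $s^it^j$, up to monomials with more letters $y$. Hence (ii), (4) and (5) give
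$$\tau b\in s^3t^2b+\mathbb Rc+I'M',\qquad\tau c\in s^6t\,c+I'M',\qquad\tau w\in s^5t^2w+\mathbb R\,xc+I'^2M'.$$

Apply $\tau$ to (4), using (i) and (5), and compare with (4) for $G'$. By (8), $s^5t^2=s^3t^3$, so $t=s^2$. Applying $\tau$ to (6) in the same way gives $s^3t^4J'=s^7t^2J$. Hence $J'=J$. Since $J$ is strictly decreasing for $\alpha\ge1$, we conclude that $\alpha'=\alpha$. ∎

## 5. Proof of Theorem 3

Suppose that $q:=q(\mathfrak g)<q(\mathfrak g')$. Then $G'\times\mathbb R^m$ maps onto the group $L$ of $\mathfrak l_{q+2}$. Apply Section 2 to the given quasi-isometry, compose each $F$ with this surjection, and restrict the action to $G$.

The graded surjection onto $\mathfrak l_{q+2}$ induced by $A$ kills $\mathbb R^m$, because the first layer of $\mathfrak l_{q+2}$ contains no nonzero central element. It sends $Y$ into $\mathbb Ry_0$, because $[Y,[X,Y]]=0$ in $\mathfrak g_\infty$. After an automorphism of $L$, it sends $X$ to $x$ and $Y$ to $y_0$.

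Let $u,v:G\to\mathbb R$ be the homomorphisms dual to $X,Y$. Let $\tilde u(g),\tilde v(g)\in\mathcal S$ be the $x$- and $y_0$-coordinates of $F(g)$. These are cocycles for $\pi_0$. By (2),
$$\|\tilde u(g)-u(g)\|+\|\tilde v(g)-v(g)\|=o(\operatorname{dist}(1,g)).\tag{9}$$

Fix $\lambda\in\{1,2\}$, let $R\to\infty$, and put $\xi=\lambda/R$. Define unitary representations of $G$ on $L^2(\mu)$ by
$$\pi(g)=e^{i\xi\tilde u(g)}\pi_0(g).$$
We will show that, at scale $R^{q-1}$ in the direction $Y$, the constant vector $\mathbf 1$ is almost an eigenvector, with frequency proportional to $\lambda^{q-1}$. The definition of $\pi$ forces the frequency to be linear in $\lambda$.

### Step 1: a relation in $\mathfrak g$

Put $Y_j=(\operatorname{ad}X)^jY$, and choose $N$ with $Y_{N+1}=0$. Let $\mathfrak n$ be the span of the Lie monomials of length at least four that contain $Y$ at least twice. Then
$$[\mathfrak k,\mathfrak k]=\mathfrak n+\mathbb R[Y,Y_1],\qquad\mathfrak g_{[4]}=\mathfrak n+\operatorname{span}\{Y_j:j\ge3\}.$$
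The elements $Y_0,\dots,Y_{q-1}$ form a basis of $\mathfrak k/[\mathfrak k,\mathfrak k]$. Also $Y_q\in[\mathfrak k,\mathfrak k]$, so $Y_j\in\mathfrak n$ for $j>q$. Since $[Y,Y_1]\in\mathfrak g_{[4]}$, there is a relation
$$[Y,Y_1]-\varepsilon Y_q-\nu=0,\qquad\nu\in\mathfrak n.\tag{10}$$
We may assume $\varepsilon\ne0$. Indeed, if $\varepsilon=0$ then $Y_q\in[\mathfrak k,\mathfrak k]=\mathfrak n$, and we can take $\varepsilon=1$ by changing $\nu$.

Write the Lie polynomial (10) as $D^XX+D^YY$ in the free associative algebra. Every word of $D^X$ contains $Y$ and has length at least two. Moreover,
$$D^Y=XY-2Y_1-\varepsilon X^q+(\text{words containing }Y\text{ of length at least three}).\tag{11}$$

### Step 2: an approximate cocycle

Let $\theta,\theta_0,\dots,\theta_q$ be the basis dual to $x,y_0,\dots,y_q$. Then $d\theta_0=0$, and $d\theta_j=-\theta\wedge\theta_{j-1}$ for $j\geq1$. The Chevalley–Eilenberg differential for $\pi$ is $d_\pi=d+i\xi\,\tilde\theta\wedge{}$. The cochain $\eta_0=\sum_{j=0}^q(i\xi)^j\tilde\theta_j$ satisfies, by telescoping,
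$$d_\pi\eta_0=(i\xi)^{q+1}\,\tilde\theta\wedge\tilde\theta_q.\tag{12}$$

Call a family $e=e_R\in\mathcal S$ *negligible* if $\|\pi_0(D)e\|\to0$ for every $D$ in the enveloping algebra of $\mathfrak g$. Such families are stable under multiplication by fixed elements of $\mathcal S$, and under $\pi(Z)$ for $Z\in\mathfrak g$. The family $\pi(Z)\mathbf 1=i\xi\,\tilde\theta(Z)$ is negligible.

Put $B=\tilde v-v$ and $\gamma=-\int\rho(z)B(\delta_Rz)\,dz$, integrating over $G$. By (9), $\|\gamma\|=o(R)$. The cocycle identity gives
$$B(g)-\pi_0(g)\gamma=\int\rho\big((\delta_R^{-1}g)^{-1}\cdot_Rz\big)\,B(\delta_Rz)\,dz.$$
Every derivative of positive order of the right side at $g=1$ has norm $O(1/R)\,o(R)$. Hence $\tilde\theta_0(Z)-dv(Z)-\pi_0(Z)\gamma$ is negligible for each $Z\in\mathfrak g$, and so is $\gamma/R$.

The cochain $\eta=\eta_0-d_\pi\gamma$ still satisfies (12), and
$$\eta(X)=e_X,\qquad\eta(Y)=\mathbf 1+e_Y,$$
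with $e_X,e_Y$ negligible. By (12),
$$\eta([Z,Z'])=\pi(Z)\eta(Z')-\pi(Z')\eta(Z)$$
up to $\xi^{q+1}$ times a fixed element of $\mathcal S$. Expanding the relation (10) by this rule gives
$$\pi(D^X)e_X+\pi(D^Y)(\mathbf 1+e_Y)=O(R^{-q-1})\quad\text{in norm}.\tag{13}$$

### Step 3: a first-order system

Put
$$\bar X=R\,\pi(X),\qquad Z_j=R^{q-1+j}\pi(Y_j),\qquad h=R^{2-q}.$$
Note that $h\to0$, since $q\geq3$. Let $\mathcal E$ be the space of families
$$e+\sum_jZ_je_j+h\sum_{j,l}Z_jZ_le_{jl},$$
where $e,e_j,e_{jl}$ are smooth vectors for $\pi$ whose norms tend to zero.

Every word containing $Y$ is a combination of monomials $W=X^aY_{j_1}\cdots Y_{j_r}$ of the same bidegree, with $r\ge1$. For these,
$$R^q\pi(W)=\begin{cases}R^{1-a-j_1}\,\bar X^aZ_{j_1},&r=1,\\[2pt] R^{-a-j_1-j_2}\,\bar X^a\,hZ_{j_1}Z_{j_2}\,\pi(Y_{j_3}\cdots Y_{j_r}),&r\ge2.\end{cases}$$
If $W$ has length at least two in $X,Y$, the power of $R$ in front is at most zero. So $R^q\pi(W)e\in\bar X^a\mathcal E$ for negligible $e$. If $W$ has length at least three, then either that power is negative or $r\ge3$. In both cases $R^q\pi(W)\mathbf 1\in\bar X^a\mathcal E$.

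Multiplying (13) by $R^q$ and using (11), we obtain
$$(\bar XZ_0-2Z_1-\varepsilon\bar X^q)\mathbf 1\in\sum_a\bar X^a\mathcal E.\tag{14}$$

We now average along $X$, as in Mautner's lemma. For $\phi\in C_c^\infty(\mathbb R,\mathbb C)$ put $Q_\phi=\int\phi(t)\pi(\exp tRX)\,dt$. Then
$$Q_\phi\bar X=-Q_{\phi'},\qquad Q_\phi Z_j=\sum_nZ_{j+n}Q_{t^n\phi/n!},\qquad Q_\phi\mathbf 1=\Big(\int\phi(t)e^{i\lambda t}dt\Big)\mathbf 1+o(1).$$
The last identity follows from (9). The first two show that $Q_\phi$ maps $\bar X^a\mathcal E$ into $\mathcal E$.

Put $m_n=\int\phi(t)e^{i\lambda t}\,t^n/n!\,dt$. Applying $Q_\phi$ to (14) and integrating by parts gives
$$\sum_{n=0}^Nm_n(i\lambda Z_n-Z_{n+1})\mathbf 1-\varepsilon(i\lambda)^qm_0\mathbf 1\in\mathcal E.$$
The numbers $m_0,\dots,m_N$ can be prescribed arbitrarily, and $Z_{N+1}=0$. Descending induction therefore yields
$$(Z_j-c_j)\mathbf 1\in\mathcal E,\qquad c_0=\varepsilon(i\lambda)^{q-1},\qquad c_j=0\quad(j\ge1).\tag{15}$$

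### Step 4: compactness

Let $K$ be the free nilpotent Lie group on $N+1$ generators, of the same class as $G$. Let $\iota_R:K\to G$ be the homomorphism whose differential sends the $j$-th generator to $R^{q-1+j}Y_j$. In the representation $\sigma=\pi\circ\iota_R$, the generators act as $Z_0,\dots,Z_N$. Put $\Delta=-\sum Z_j^2$. We use two standard facts about the stratified group $K$.

* The heat kernel $p_t$ is a Schwartz probability density, $p_{h^2}$ is the push-forward of $p_1$ by $\delta_h$, and $P_t:=\sigma(p_t)=e^{-t\Delta}$ [FS, Chapter 1].
* For a word $W$ of length $2n$ in the generators, $\|W\psi\|\le C_n(\|\Delta^n\psi\|+\|\psi\|)$ in $L^2(K)$, for $\psi\in C_c^\infty(K)$ [Fo, Section 4].

The second inequality holds, with constants independent of $\sigma$, for smooth vectors $\psi$ of $\sigma$. To see this, apply it to the Hilbert-valued functions $\chi(\delta_{1/r}k)\sigma(k)\psi$, with $0\ne\chi\in C_c^\infty(K)$, and let $r\to\infty$.

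For fixed $k\in K$, the element $\iota_R(\delta_hk)$ is a fixed finite product of elements $\exp(tR^{j+1}Y_j)$. It has length $O(R)$ and lies in $\ker u$. By (9) and dominated convergence,
$$\|P_{h^2}\mathbf 1-\mathbf 1\|\to0.\tag{16}$$

Fix $s>0$, and for large $R$ put $\psi=\int_{h^2}^sP_t\mathbf 1\,dt$. Then $\Delta\psi=P_{h^2}\mathbf 1-P_s\mathbf 1$, and
$$\|\psi\|\le s,\qquad\|\Delta\psi\|\le2,\qquad h^2\|\Delta^2\psi\|\le2.$$
Hence $\|Z_j\psi\|\le\sqrt{2s}$ and $\|Z_lZ_j\psi\|=O(1)$. Also
$$h^2\|Z_nZ_lZ_j\psi\|^2\le\|Z_lZ_j\psi\|\cdot h^2\|Z_n^2Z_lZ_j\psi\|=O(1).$$
So the inner product of $Z_j\psi$ with any element of $\mathcal E$ tends to zero. By (15),
$$\langle\mathbf 1,\Delta\psi\rangle=\sum_j\langle Z_j\mathbf 1,Z_j\psi\rangle=c_0\langle\mathbf 1,Z_0\psi\rangle+o(1).$$
With (16), this gives
$$0\le1-\langle P_s\mathbf 1,\mathbf 1\rangle\le|c_0|\sqrt{2s}+o(1).\tag{17}$$

### Step 5: the contradiction

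Let $\varphi$ be any weak-star limit in $L^\infty(K)$ of the functions $\varphi_R(k)=\langle\sigma(k)\mathbf 1,\mathbf 1\rangle$. By (15), its distributional derivative along the $j$-th left-invariant generator is $c_j\varphi$. Thus $\varphi(k)=Ce^{c_0k_0}$, where $k_0$ is the coordinate dual to the zeroth generator.

By (17), $\int p_s\varphi\to1$ as $s\to0$, so $C=1$. As $\varphi$ is bounded, $c_0$ is imaginary. It follows that
$$\|\sigma(k)\mathbf 1-e^{c_0k_0}\mathbf 1\|^2=2-2\operatorname{Re}\big(e^{-c_0k_0}\varphi_R(k)\big)\to0\quad\text{in }L^1_{\rm loc}(K).$$
In other words, locally in measure on $K\times\Omega$,
$$\exp\big(i\lambda\,\tilde u(\iota_Rk)/R\big)\longrightarrow\exp\big(\varepsilon(i\lambda)^{q-1}k_0\big),\qquad\lambda=1,2.$$
The left side for $\lambda=2$ is the square of the left side for $\lambda=1$. Since $\varepsilon\ne0$, this forces $2^{q-1}=2$, contradicting $q\ge3$.

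Hence $q(\mathfrak g)\ge q(\mathfrak g')$, and equality follows by symmetry. ∎

## 6. Proof of Corollary 4

**(a)** By Pansu's theorem, $\mathfrak g_\infty\cong\mathfrak g'$. We may assume that $n=\dim\mathfrak g\ge4$. By Vergne [Ve], $\mathfrak g'$ is either $\mathfrak l_n$ or, for even $n\ge6$, the algebra $\mathfrak q_n$, whose ideal $\mathfrak k$ is a Heisenberg algebra.

In the first case, Theorem 3 gives $q(\mathfrak g)=n-1$. So $\mathfrak k$ is abelian and $\mathfrak g\cong\mathfrak l_n$.

In the second case $q(\mathfrak g)=n-2$, so $[\mathfrak k,\mathfrak k]$ is the one-dimensional centre $\mathfrak z$ of $\mathfrak g$. The bracket on $\mathfrak k/\mathfrak z$ is nondegenerate, because its associated graded is. After adding an element of $\mathfrak k$ to $X$, we may therefore assume that $\operatorname{ad}X$ preserves a complement $E$ of $\mathfrak z$ in $\mathfrak k$. It acts on $E$ as a regular nilpotent element of $\mathfrak{sp}(E)$. These elements form one orbit under symplectic similitudes, so $\mathfrak g\cong\mathfrak q_n$.

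**(b)** Multiplying by a Euclidean factor, we may assume that the dimension is six, since abelian direct factors cancel in isomorphisms of Lie algebras.

We use de Graaf's list [dG] of the 34 real nilpotent Lie algebras of dimension six. By Pansu's theorem, only algebras with the same Carnot algebra need to be compared. These fall into six classes: $\{L_{6,14},L_{6,16}\}$, $\{L_{6,15},L_{6,17},L_{6,18}\}$, and the classes I–IV below. In the first two classes, $q$ takes the values $3,4$ and $3,4,5$ respectively, so Theorem 3 separates their members.

For I–IV we use the invariance of the cohomology ring [Sa, GK], and in particular of the cubic form $\omega\mapsto\omega^3$ on $H^2$. In the table, $ij$ means $e^i\wedge e^j$. The letters $a,b,c,d$ are the coefficients of the first four listed classes. The cubic is the Pfaffian of $\omega$, up to a constant.

| Class | Algebras | $(de^1,\dots,de^6)$ | Basis of $H^2$ | Cubic |
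|---|---|---|---|---|
| I | $L_{6,3}$ | $(0,0,12,13,0,0)$ | $14,23,56,15,16,25,26$ | $abc$ |
| I | $L_{6,5}$ | $(0,0,12,0,13+24,0)$ | $15+34,23,46,26,14,24,16$ | $a(bc+ad)$ |
| I | $L_{6,10}$ | $(0,0,12,0,0,13+45)$ | $14,15,23,24,25,45$ | $0$ |
| II | $L_{6,9}$, $L_{6,24}(t)$ | $(0,0,12,0,13+s\,24,23+t\,14)$ | $15+s\,34,\ 16+25,\ 26-t\,34,\ 14,24$ | $(ac-b^2)(sa-tc)$ |
| III | $L_{6,25}$, $L_{6,23}$ | $(0,0,12,0,13+s\,24,14)$ | $15+s\,34,\ 26-34,\ 23,46,16,24$ | $a(cd-b^2+sab)$ |
| IV | $L_{6,7},L_{6,6},L_{6,12},L_{6,11}$ | $(0,0,12,13,0,14+s\,23+t\,25)$ | $16+s\,24+t\,35,\ 26-34,\ 15,25,23$ | $b^2c-abd-st\,a^3$ |
| IV | $L_{6,13}$ | $(0,0,12,0,13+24,15+34)$ | $16-45,\ 23,14,24$ | $a^2b$ |

*Class I.* The three cubics have different factorisation types.

*Class II.* Here $(s,t)=(0,0)$, or $s=1$ and $t\in\{1,0,-1\}$. The cubic vanishes in the first case. In the other three it defines a conic and a line meeting in two, one and no real points respectively.

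*Class III.* Here $s=0$ or $s=1$, and the quadratic factor has rank three or four respectively.

*Class IV.* Here $(s,t)=(0,0),(1,0),(0,1),(1,1)$, in the order listed. The cubic singles out $L_{6,11}$, where it is irreducible, and $L_{6,13}$, where it has a repeated factor.

The algebras $L_{6,7}=L_{5,7}\times\mathbb R$ and $L_{6,6}=L_{5,6}\times\mathbb R$ are separated by Theorem 3, since $q(L_{5,7})=4$ and $q(L_{5,6})=3$. Contraction with the factor $\mathbb R$ gives each of their cohomology rings a derivation of degree $-1$ that is nonzero on $H^1$.

It remains to show that the ring of $L_{6,12}$ has no such derivation $\iota$. Its $H^1$ has basis $e^1,e^2,e^5$. The relation $[e^1][e^2]=0$ forces $\iota[e^1]=\iota[e^2]=0$. Next,
$$e^1\wedge(e^{26}-e^{34})+2e^2\wedge(e^{16}+e^{35})=3\,e^5\wedge e^{23}-de^{36}.$$
Applying $\iota$ in cohomology shows that $\iota[e^5]\,[e^{23}]$ lies in $H^1\cdot H^1=\langle[e^{15}],[e^{25}]\rangle$. Hence $\iota[e^5]=0$. This separates $L_{6,12}$ from the two products and completes the classification. ∎
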